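\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\I{\mathcal I}
\def\U{\mathcal U}
\renewcommand{\phi}{\varphi}

\title[Self-avoiding walk on linear and hyperbolic groups]{Self-avoiding walk on non-amenable linear\\ and hyperbolic groups is ballistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the self-avoiding walks of length $n$ in the Cayley graph of a non-amenable group, for an arbitrary finite generating set. It is a well-known question whether most of them end at a distance of order $n$ from their starting point. We prove that they do if the group is hyperbolic, acylindrically hyperbolic or linear, and more generally if it has an unbounded quasi-morphism, a non-elementary action on a hyperbolic space, or an infinite linear quotient. In all these cases we also prove that the number of walks is purely exponential in $n$.
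\end{abstract}

\maketitle

%======================================

\section{Self-avoiding walks on non-amenable groups}

Let $\Gamma$ be the Cayley graph of an infinite group $G$ with respect to a finite generating set. A walk in $\Gamma$ is \emph{self-avoiding} if it visits no vertex twice. Let $c_n$ be the number of such walks with $n$ steps starting at a given vertex. Since $c_{m+n}\leqslant c_mc_n$, the \emph{connective constant} $\mu=\lim c_n^{1/n}$ exists, and $c_n\geqslant\mu^n$.

If $G$ is non-amenable, one expects self-avoiding walks to behave as they do in a tree. This expectation has two standard forms. The first is that a typical walk is \emph{ballistic}: the distance between its endpoints is of order $n$. Duminil-Copin and Hammond \cite{DCH} proved that this fails in $\Z^d$ for $d\geqslant 2$, and asked whether it holds in every non-amenable Cayley graph; see also the survey \cite{GLsurvey}. The second is that $c_n/\mu^n$ is bounded.

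Results of these kinds are known for several families of graphs: non-amenable Cayley graphs of large girth \cite{NP}, regular tilings of the hyperbolic plane \cite{MW,Panagiotis}, free products \cite{GM} and graphs with more than one end \cite{Li,LLP}. The work closest to ours is that of Hutchcroft \cite{HutchcroftSAW}, who proved both statements for graphs with a transitive non-unimodular group of automorphisms. As far as we know, neither statement had been proved for all Cayley graphs of hyperbolic groups, of mapping class groups, or of $SL_3(\Z)$. For the corresponding questions about percolation on hyperbolic and acylindrically hyperbolic groups, see \cite{HutchcroftPerc,ChoiSeo}. We prove the following.

\begin{corollary}\label{C:main}
Let $G$ be a finitely generated non-amenable group. Suppose that some finite index subgroup of $G$
\begin{itemize}
\item[(a)] has an unbounded quasi-morphism to $\R$, or
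\item[(b)] acts by isometries on a geodesic Gromov-hyperbolic space, with two loxodromic elements having no common fixed point at infinity, or
\item[(c)] has a finite-dimensional linear representation, over some field, with infinite image.
\end{itemize}
Then for every finite generating set of $G$ there are constants $A,\varepsilon>0$ such that, for all $n$,
$$
\frac{|\text{self-avoiding walks of length $n$ from $1$ ending in }B_\Gamma(1,\varepsilon n)|}{c_n}\ \leqslant\ A\,e^{-\varepsilon n}
$$
and
$$
\mu^n\ \leqslant\ c_n\ \leqslant\ A\,\mu^n .
$$
\end{corollary}

Case (b) contains the acylindrically hyperbolic groups \cite{Osin}, hence the non-elementary hyperbolic groups and the mapping class groups of closed surfaces of genus at least two. Case (c) answers both questions for all non-amenable linear groups. Case (a) contains every non-amenable group which maps onto $\Z$. We do not settle the questions for all non-amenable groups; see Remark~\ref{R:limits}.

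Our starting point is an idea of Cumplido and Wiest \cite{CW}. They found a finite set of mapping classes such that every mapping class becomes pseudo-Anosov after multiplication by one of them. A bounded correction of this kind costs only a constant factor when one counts. They also record a second proof, due to Bestvina, which uses a quasi-morphism. We shall make such corrections to walks rather than to group elements. We need the corrected walks to stay self-avoiding when placed end to end, so we ask that the correction lands in a semigroup on which lengths add up.

\medskip
{\bf Condition $(*)$ } A group $H$ satisfies $(*)$ if there are a function $\ell\colon H\to\R$ which is unbounded above, a subsemigroup $\Sigma\subset H$, a finite set $F\subset\Sigma$ and a constant $C\geqslant 0$ such that
\begin{itemize}
\item $\ell(gh)\leqslant\ell(g)+\ell(h)$ for all $g,h\in H$,
\item $\ell(gh)\geqslant\ell(g)+\ell(h)-C$ for all $g,h\in\Sigma$, and
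\item for every $g\in H$ there are $f,f'\in F$ with $fgf'\in\Sigma$.
\end{itemize}
\medskip

The function $\ell$ need not be symmetric or positive. We verify $(*)$ in Section~\ref{S:Examples}. Corollary~\ref{C:main} then follows from the next theorem, where $|\omega|$ denotes the number of steps of a walk $\omega$.

\begin{theorem}[Boundedness of the critical two-point function]\label{T:main}
Let $\Gamma$ be a connected, locally finite, vertex-transitive graph. Suppose that a non-amenable group $H$ satisfying $(*)$ acts on $\Gamma$ by automorphisms, freely on the vertices and with finitely many orbits. Then the matrix
$$
M(x,y)\ =\ \sum_{\omega\text{ self-avoiding from }x\text{ to }y}\mu^{-|\omega|}
$$
defines a bounded operator on $\ell^2(\Gamma)$.
\end{theorem}

The proof adapts two classical tools: the decomposition of a walk into bridges, due to Hammersley and Welsh \cite{HW}, and Kesten's decomposition of a bridge into irreducible ones \cite{KestenSAW}. Bridges on graphs with a height function were studied in \cite{GLlocality,HutchcroftSAW}, and our use of the operator norm follows \cite{HutchcroftPerc}. Here the group need not preserve any height differences, and $(*)$ only lets us join bridges at a bounded cost. The main new step, Lemma~\ref{L:bridges}, shows that non-amenability outweighs this cost.

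%==============================================

\section{Proofs}\label{S:Proofs}

{\bf Proof of Theorem~\ref{T:main} } \ We identify $\Gamma$ with its vertex set and write $d_\Gamma$ for the graph distance. A walk is said to lie in a set if its vertices do. All constants may depend on $\Gamma$, on $H$ and on the data in $(*)$. Note that $H$ is finitely generated. Non-amenability will be used in the following form \cite{KestenAmen}.

\begin{theorem}[Kesten]\label{T:Kesten}
If the support of a symmetric, finitely supported probability measure generates a non-amenable group $H$, then convolution by this measure has norm less than $1$ on $\ell^2(H)$.
\end{theorem}

Let $\A$ be an $H$-invariant set of walks. Its \emph{weight} $w(\A)$ is the sum of $\mu^{-|\omega|}$ over one walk $\omega$ from each $H$-orbit in $\A$. Its \emph{norm} $\|\A\|\in[0,\infty]$ is the operator norm on $\ell^2(\Gamma)$ of the matrix whose $(x,y)$ entry is the sum of $\mu^{-|\omega|}$ over the walks in $\A$ from $x$ to $y$. The norm is monotone, countably subadditive, submultiplicative under concatenation of walks, and unchanged by reversing them. As the action is free, the matrix of a single orbit has at most one non-zero entry in each row and column. Hence
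$$
\|\A\|\ \leqslant\ w(\A).
$$
We have to show that the set of all self-avoiding walks has finite norm.

\medskip
\emph{Half-spaces and blocks.} Fix an equivariant map $x\mapsto[x]$ from $\Gamma$ to $H$, and put
$$
d(x,y)=\ell([x]^{-1}[y]),\qquad b(x)=\sup_{\gamma\in\Sigma}\ \big(\ell(\gamma)-\ell([x]^{-1}\gamma)\big).
$$
Then $d$ satisfies the triangle inequality, and $b(x)\leqslant\ell([x])$. Choose $\kappa\geqslant1$ such that $d(x,y)\leqslant\kappa$ whenever $d_\Gamma(x,y)\leqslant1$. The function $b$ is $\kappa$-Lipschitz on $\Gamma$, and so is $d$ in each variable.

The \emph{gain} of $g\in\Sigma$ is $\tau(g)=\ell(g)-C$. It satisfies $\tau(gh)\geqslant\tau(g)+\tau(h)$. Replacing $\gamma$ by $g\gamma$ in the definition of $b$ gives
\begin{equation}\label{E:gain}
b(gx)\ \geqslant\ b(x)+\tau(g)\qquad(g\in\Sigma,\ x\in\Gamma).
\end{equation}
Together with the definition of $b$ and the bound $b(\gamma x)\leqslant\ell(\gamma[x])$, this yields
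\begin{equation}\label{E:sandwich}
\ell(\gamma)-\ell([x]^{-1}\gamma)\ \leqslant\ b(x)\ \leqslant\ \ell(\gamma[x])-\ell(\gamma)+C\qquad(\gamma\in\Sigma,\ x\in\Gamma).
\end{equation}

Multiplication by an element of $F$, on either side, changes $\ell$ by at most $C_0=\max_{f\in F}|\ell(f^{\pm1})|$. So $\ell$ is unbounded above on $\Sigma$, and we can fix $a\in\Sigma$ with $\tau(a)\geqslant1$. Fix also a vertex $v_0$ and a walk $\pi$ from $v_0$ to $av_0$. By \eqref{E:gain} there is $j_0\geqslant1$ such that the connected sets
$$
Z^+=\bigcup_{j\geqslant j_0}a^j\pi\qquad\text{and}\qquad Z^-=\bigcup_{j<-j_0}a^j\pi
$$
lie in $\{b>0\}$ and in $\{b\leqslant0\}$, respectively. Let $\zeta$ be a shortest walk from $Z^-$ to $Z^+$, and let $o$ be its last vertex. We define
$$
\Gamma^-=\{b\leqslant0\}\cup\zeta,\qquad\Gamma^+=(\Gamma\setminus\Gamma^-)\cup\{o\}.
$$
Then $\Gamma^+\cap\Gamma^-=\{o\}$, while $Z^+\subset\Gamma^+$ and $Z^-\cup\zeta\subset\Gamma^-$. For some $D\geqslant1$ we have
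\begin{equation}\label{E:half}
\{b>D\}\subset\Gamma^+\subset\{b>0\},\qquad\{b\leqslant0\}\subset\Gamma^-\subset\{b\leqslant D\}.
\end{equation}
By \eqref{E:gain}, it follows that
\begin{equation}\label{E:nested}
g\Gamma^+\subset\Gamma^+\quad\text{and}\quad\Gamma^-\subset g\Gamma^-\qquad\text{if }g\in\Sigma\text{ and }\tau(g)\geqslant D.
\end{equation}

For such an element $g$, a \emph{block} with \emph{label} $g$ is a self-avoiding walk from $o$ to $go$ which lies in $\Gamma^+\cap g\Gamma^-$. Its gain is $\tau(g)$. If $\theta,\theta'$ are blocks with labels $g,g'$, their \emph{product} is the concatenation $\theta\cdot g\theta'$. It is self-avoiding, because $g\Gamma^-\cap g\Gamma^+=\{go\}$. By \eqref{E:nested}, it is a block with label $gg'$.

\begin{lemma}\label{L:blocks}
For every $g\in\Sigma$ and all sufficiently large $n$, there is a block with label $a^nga^n$.
\end{lemma}

{\bf Proof of Lemma~\ref{L:blocks} } Fix a walk $\pi^+$ in $Z^+$ from $o$ to $a^{j_0}v_0$, a walk $\pi^-$ in $Z^-\cup\zeta$ from $a^{-j_0}v_0$ to $o$, and a walk $\pi_g$ from $v_0$ to $gv_0$. For $n>j_0$, the walks
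$$
\alpha_n=\pi^+\cdot a^{j_0}\pi\cdots a^{n-1}\pi\qquad\text{and}\qquad\beta_n=a^{-n}\pi\cdots a^{-j_0-1}\pi\cdot\pi^-
$$
lie in $\Gamma^+$ and in $\Gamma^-$, respectively. By \eqref{E:gain}, $b$ is bounded above on $a^{-n}\alpha_n$ and bounded below on $a^n\beta_n$, independently of $n$.

Put $h=a^nga^n$, and consider the walk $\alpha_n\cdot a^n\pi_g\cdot h\beta_n$ from $o$ to $ho$. By \eqref{E:gain} again, we have $b(x)\geqslant n-O(1)$ on its second and third parts, and $b(h^{-1}x)\leqslant-n+O(1)$ on its first and second parts. So for large $n$ it lies in $\Gamma^+\cap h\Gamma^-$, and $\tau(h)\geqslant D$. Erasing its loops gives a block. \hfill$\Box$
\medskip

In particular there are blocks of arbitrarily large gain. Moreover, the corrections in $(*)$ can be made with blocks. Indeed, fix a large $n$, and let $\mathcal F$ consist of one block with label $a^nfa^n$ for each $f\in F$. Applying $(*)$ to $a^nga^n$, we obtain:
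\begin{equation}\label{E:correct}
\text{for every }g\in H,\text{ there are labels }f,f'\text{ of blocks in }\mathcal F\text{ with }fgf'\in\Sigma.
\end{equation}

\medskip
\emph{Bridges.} Let $X\subset\Gamma$ be finite, let $x\in X$, and let $R,T\geqslant0$. We say that $x$ is
\begin{itemize}
\item an \emph{$R$-entrance} of $X$ if, for some $p\in H$, there is a self-avoiding walk $\alpha$ of length at most $R$ from $po$ to $x$ with $\alpha\cap X=\{x\}$ and $\alpha\cup X\subset p\Gamma^+$;
\item an \emph{$R$-exit} of $X$ if, for some $q\in H$, there is a self-avoiding walk $\beta$ of length at most $R$ from $x$ to $qo$ with $\beta\cap X=\{x\}$ and $\beta\cup X\subset q\Gamma^-$;
\item \emph{$T$-low} in $X$ if there is $c\in\Gamma$ with $d(v,c)\leqslant d(x,c)+T$ for all $v\in X$;
\item \emph{$T$-high} in $X$ if there is $c\in\Gamma$ with $d(c,v)\leqslant d(c,x)+T$ for all $v\in X$.
\end{itemize}
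Each of these four properties passes to subsets of $X$ containing $x$.

\begin{lemma}\label{L:exits}
For every $T\geqslant 0$ there is $R=R(T)$ with the following property. In any finite set $X$, every $T$-high vertex is within distance $R$ of an $R$-exit, and every $T$-low vertex is within distance $R$ of an $R$-entrance.
\end{lemma}

{\bf Proof of Lemma~\ref{L:exits} } Let $x$ be $T$-high, with $c$ as in the definition. Choose $f,f'\in F$ with $\gamma=f[c]^{-1}[x]f'\in\Sigma$, and put $q_0=[x]f'$. For $v\in X$, inequality \eqref{E:sandwich} gives
$$
b(q_0^{-1}v)\ \leqslant\ \ell(f[c]^{-1}[v])-\ell(\gamma)+C\ \leqslant\ T+3C_0+C .
$$
A geodesic $\sigma$ from $x$ to $q_0o$ has bounded length. Hence $b(q_0^{-1}v)\leqslant T'$ for all $v\in X\cup\sigma$, where $T'$ depends only on $T$. Fix a block $\theta$ whose label $t$ has gain at least $T'$, and put $q=q_0t$. By \eqref{E:gain} and \eqref{E:half}, both $X$ and the walk $\sigma\cdot q_0\theta$ lie in $q\Gamma^-$. This walk goes from $x$ to $qo$, and its length is bounded in terms of $T$. Its last vertex in $X$ is the required exit, as one sees by erasing the loops from the remaining part.

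Now let $x$ be $T$-low. Choose $f,f'\in F$ with $\gamma=f[x]^{-1}[c]f'\in\Sigma$, and put $p_0=[x]f^{-1}$. For $v\in X$,
$$
b(p_0^{-1}v)\ \geqslant\ \ell(\gamma)-\ell([v]^{-1}[c]f')\ \geqslant\ -T-3C_0 .
$$
Thus $b(p_0^{-1}v)\geqslant-T''$ on $X$ and on a geodesic $\sigma$ from $p_0o$ to $x$, where $T''$ depends only on $T$. Fix a block $\theta$ whose label $t$ has gain greater than $T''+D$, and put $p=p_0t^{-1}$. Then $X$ and the walk $p\theta\cdot\sigma$ lie in $p\Gamma^+$. The first vertex of this walk in $X$ is the required entrance. \hfill$\Box$
\medskip

An \emph{$R$-bridge} is a self-avoiding walk which starts at an $R$-entrance and ends at an $R$-exit of its own vertex set. Let $\B(R,L)$ be the set of $R$-bridges whose endpoints are at distance at least $L$ in $\Gamma$. It is $H$-invariant. The next lemma is our version, for walks, of the bounded correction in \cite{CW}.

\begin{lemma}\label{L:complete}
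For every $R$ there is an integer $R'\geqslant1$ such that every walk in $\B(R,R')$ has a translate which can be extended to a block by adding at most $R'$ steps at each end.
\end{lemma}

{\bf Proof of Lemma~\ref{L:complete} } Let $\omega$ be an $R$-bridge, and let $p,\alpha,q,\beta$ be as in the definitions of its entrance and exit. By \eqref{E:correct}, there are blocks $\phi,\phi'\in\mathcal F$ with labels $f,f'$ such that $\gamma=fp^{-1}qf'\in\Sigma$. Translate $\omega$ so that $p=f$; then $\gamma=qf'$. The walk
$$
\eta=\phi\cdot\alpha\cdot\omega\cdot\beta\cdot q\phi'
$$
goes from $o$ to $\gamma o$. Its initial part $\phi\cdot\alpha\cdot\omega$ is self-avoiding, since $\phi\subset p\Gamma^-$ and $\alpha\cdot\omega\subset p\Gamma^+$, and it lies in $\Gamma^+$ by \eqref{E:nested}. In the same way, its final part $\omega\cdot\beta\cdot q\phi'$ is self-avoiding and lies in $\gamma\Gamma^-$.

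The pieces added to $\omega$ have lengths bounded in terms of $R$. Hence there is $D'$, depending only on $R$, such that
$$
b(v)\geqslant-D'\quad\text{and}\quad b(\gamma^{-1}v)\leqslant D'\qquad\text{for all }v\in\eta .
$$
Since $b(\gamma o)\leqslant\ell(\gamma)+\ell([o])$, we can enlarge $D'$ so that also $\tau(\gamma)\geqslant-D'$. Fix a block $\theta$ whose label $t$ has gain greater than $D'+D$, and consider the walk
$$
\widehat\omega=\theta\cdot t\eta\cdot t\gamma\theta
$$
from $o$ to $t\gamma t\,o$. The elements $t\gamma$, $\gamma t$ and $t\gamma t$ have gain at least $D$. So the first and last parts of $\widehat\omega$ lie in $\Gamma^+\cap t\gamma t\,\Gamma^-$ by \eqref{E:nested}. The middle part does too, by \eqref{E:gain} and \eqref{E:half}.

The part of $\widehat\omega$ up to the end of $t\omega$ is self-avoiding, because $\theta\subset t\Gamma^-$ and the rest of this part lies in $t\Gamma^+$. Likewise, the part from the beginning of $t\omega$ onwards is self-avoiding. Finally, the two walks attached to the ends of $t\omega$ have length at most some integer $R''$ depending only on $R$. They are disjoint if the endpoints of $\omega$ are at distance at least $R'=2R''+1$, and then $\widehat\omega$ is a block. \hfill$\Box$

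\medskip
\emph{The norm of the bridges.} We first construct a family of blocks whose norm is much smaller than its weight.

\begin{lemma}\label{L:markers}
There are constants $\rho<1$ and $A_0$ with the following property. For every $k\geqslant1$ there is a non-empty $H$-invariant set $\U$ of translates of blocks, all of gain at least $k$ and all of the same length $N\in[k,A_0k]$, such that
$$
\|\U\|\ \leqslant\ A_0\,k^2\rho^k\,w(\U).
$$
\end{lemma}

{\bf Proof of Lemma~\ref{L:markers} } By the last part of $(*)$, $\Sigma$ generates the group $H$. Hence some finite set $E_0\subset\Sigma$ does. For a large $n$, every element of $E=a^n(\{a\}\cup aE_0)a^n$ is the label of a block; we fix one block for each. The set $E^{-1}E$ contains $a^{-n}E_0a^n$, so it generates $H$. Let $\nu$ be the uniform probability measure on $E$, and let $\check\nu(g)=\nu(g^{-1})$. Theorem~\ref{T:Kesten}, applied to $\check\nu*\nu$, shows that convolution by $\nu$ has norm $\rho<1$.

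For each $g\in E^k$, choose a product $u_g$ of $k$ of the fixed blocks which has label $g$. Its gain is at least $k$, and its length is between $k$ and $O(k)$. Sort the elements $g\in E^k$ according to the length of $u_g$ and the integer part of $\log_2\nu^{*k}(g)$. Since $\nu^{*k}(g)\geqslant|E|^{-k}$, there are $O(k^2)$ classes. Let $U$ be a class of largest $\nu^{*k}$-measure. The uniform probability measure on $U$ is pointwise at most $2\nu^{*k}/\nu^{*k}(U)$, so convolution by it has norm $O(k^2\rho^k)$.

Let $\U$ be the set of translates of the blocks $u_g$ with $g\in U$, and let $N$ be their length. Then $w(\U)=\mu^{-N}|U|$. The matrix of $\U$ is supported on $Ho\times Ho$, where it is the matrix of convolution by $\mu^{-N}\mathbf 1_U$. The inequality follows. \hfill$\Box$

\begin{lemma}\label{L:bridges}
For every $R$, the norm $\|\B(R,L)\|$ tends to $0$ as $L\to\infty$.
\end{lemma}

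{\bf Proof of Lemma~\ref{L:bridges} } Take $R'$ from Lemma~\ref{L:complete}, and write $\B=\B(R,R')$. Take $\U$ and $N$ from Lemma~\ref{L:markers}, for an integer $k\geqslant D+2\kappa R'$ to be chosen below. Call a walk in $\B$ \emph{irreducible} if it is not of the form $\omega'\cdot u\cdot\omega''$ with $\omega',\omega''\in\B$ and $u\in\U$. Let $\I$ be the set of irreducible walks. We claim that
\begin{equation}\label{E:Kraft}
w(\I)\,w(\U)\ \leqslant\ 5e\,(R'+1)^2\mu^{2R'}\,N .
\end{equation}

For each $H$-orbit in $\I$, choose a representative $\omega$ and a block $\widehat\omega$ extending it, as in Lemma~\ref{L:complete}. Given representatives $\omega_1,\ldots,\omega_m$ and blocks $u_1,\ldots,u_m\in\U$ starting at $o$, let $W$ be the product of the blocks
$$
\widehat\omega_1,\ u_1,\ \widehat\omega_2,\ u_2,\ \ldots,\ \widehat\omega_m,\ u_m .
$$
It is a self-avoiding walk starting at $o$. We keep the names $\omega_j$, $\widehat\omega_j$, $u_j$ for the corresponding segments of $W$. Our aim is to bound the number of sequences which give the same $W$.

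A \emph{cut} of $W$ is a segment which belongs to $\U$, going from $po$ to $qo$ say, such that the part of $W$ before it lies in $p\Gamma^-$ and the part after it lies in $q\Gamma^+$. This notion depends only on $W$. Every $u_j$ is a cut, since products of blocks are blocks. Suppose that $x$ is in the part before a cut and $y$ is in the part after it. Then $b(p^{-1}x)\leqslant D$, whereas $b(p^{-1}y)>\tau(p^{-1}q)\geqslant k$. Therefore
\begin{equation}\label{E:far}
d_\Gamma(x,y)\ \geqslant\ (k-D)/\kappa\ \geqslant\ R'.
\end{equation}

No $\omega_j$ contains three pairwise edge-disjoint cuts. Otherwise, write $\omega_j=\omega'\cdot u\cdot\omega''$, where $u$ is the middle one. The walk $\omega'$ inherits its $R$-entrance from $\omega_j$, and its last vertex is a $0$-exit by the definition of a cut. Its endpoints are at distance at least $R'$, by \eqref{E:far} applied to the first cut. So $\omega'\in\B$. In the same way $\omega''\in\B$, which contradicts irreducibility.

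Every cut has $N$ edges, so at most $2N$ cuts are contained in $\omega_j$. At most $N$ further cuts have their first edge in $\omega_j$. At most $2R'+N\leqslant2N$ have their first edge elsewhere in $\widehat\omega_j$ or in $u_j$. Thus $W$ has at most $5Nm$ cuts, and there are at most $\binom{5Nm}{m}\leqslant(5eN)^m$ possibilities for the positions of $u_1,\ldots,u_m$. These positions determine the blocks $u_j$ and $\widehat\omega_j$, and then each $\omega_j$ is determined up to $(R'+1)^2$ possibilities.

For $0<z<1/\mu$, let $w_z$ be defined like $w$, with $z^{|\omega|}$ in place of $\mu^{-|\omega|}$. Summing $z^{|W|}$ over all sequences, we obtain
$$
\big(z^{2R'}w_z(\I)\,w_z(\U)\big)^m\ \leqslant\ \big(5eN(R'+1)^2\big)^m\ \sum_{n\geqslant0}c_nz^n .
$$
The last sum is finite and independent of $m$. Taking $m$th roots, letting $m\to\infty$ and then $z\to1/\mu$, we get \eqref{E:Kraft}.

In particular $w(\I)$ is finite. Since $R'$ does not depend on $k$, inequality \e{}\eqref{E:Kraft} and Lemma~\ref{L:markers} give $w(\I)\,\|\U\|=O(k^3\rho^k)$. We now fix $k$ so that $w(\I)\,\|\U\|\leqslant\frac12$.

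By induction on length, every walk in $\B$ is a concatenation of some number $m$ of irreducible walks, separated by $m-1$ walks from $\U$. Let $\I_n$ be the set of irreducible walks of length $n$. For $L\geqslant R'$, it follows that
$$
\|\B(R,L)\|\ \leqslant\ \sum_{m\geqslant1}\ \ \sum_{n_1+\cdots+n_m+(m-1)N\geqslant L}w(\I_{n_1})\cdots w(\I_{n_m})\,\|\U\|^{m-1}.
$$
Without the restriction involving $L$, this series has sum at most $2w(\I)<\infty$. So the right-hand side tends to $0$. \hfill$\Box$

\medskip
\emph{Cutting a walk into bridges.} Let $R_1=R(0)$ be given by Lemma~\ref{L:exits}, and put $T_1=\kappa R_1$. In any finite set, a vertex within distance $R_1$ of a $0$-high vertex is $T_1$-high, and similarly for low vertices. Using Lemma~\ref{L:bridges}, choose $L_1\geqslant1$ with $\|\B(R_1,L_1)\|\leqslant\frac14$. Then put
$$
T_2=T_1+\kappa(L_1+R_1),\qquad R_2=\max\{R_1,R(T_2)\},
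$$
and choose $L_2\geqslant1$ with $\|\B(R_2,L_2)\|\leqslant\frac14$. For $i=1,2$, let $\B_i$ consist of the walks in $\B(R_i,L_i)$ and their reverses, so that $\|\B_i\|\leqslant\frac12$.

Consider a self-avoiding walk with vertex set $X$ and first vertex $x$. We put it
\begin{itemize}
\item in $\A_1$ if $x$ is a $T_1$-low $R_1$-entrance or a $T_1$-high $R_1$-exit of $X$;
\item in $\A_2$ if $x$ is an $R_2$-entrance or an $R_2$-exit of $X$, and every vertex of $X$ is both $T_2$-high and $T_2$-low;
\item in $\A_3$ if $X$ is contained in the ball of radius $L_2+R_2$ about $x$.
\end{itemize}
The walks in $\A_3$ have bounded length, so $\|\A_3\|\leqslant w(\A_3)<\infty$.

A walk in $\A_2\setminus\A_3$ has a vertex at distance more than $L_2+R_2$ from $x$. By Lemma~\ref{L:exits}, $X$ then has both an $R_2$-exit and an $R_2$-entrance at distance at least $L_2$ from $x$. Cut the walk at this exit if $x$ is an entrance, and at this entrance otherwise. The first part is in $\B_2$, and the second is a shorter walk in $\A_2$. By induction on length,
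$$
\|\A_2\|\ \leqslant\ \sum_{m\geqslant0}\|\B_2\|^m\,\|\A_3\|\ \leqslant\ 2\,\|\A_3\| .
$$

Next take a walk in $\A_1$ for which $x$ is a $T_1$-low $R_1$-entrance, with $c$ as in the definition of a low vertex. Let $y\in X$ maximise $d(x,y)$; it is $0$-high. If $d_\Gamma(x,y)\geqslant L_1+R_1$, we cut the walk at an $R_1$-exit within distance $R_1$ of $y$. The first part is in $\B_1$, and the second is a shorter walk in $\A_1$. Otherwise, for every $v\in X$ we have
$$
-T_1\ \leqslant\ d(x,c)-d(v,c)\ \leqslant\ d(x,v)\ \leqslant\ \kappa(L_1+R_1).
$$
So for all $v,v'\in X$,
$$
d(x,v')\leqslant d(x,v)+T_2\qquad\text{and}\qquad d(v',c)\leqslant d(x,c)+T_1\leqslant d(v,c)+T_2 .
$$
Thus every $v$ is $T_2$-high and $T_2$-low, and the walk is in $\A_2$. If $x$ is a $T_1$-high $R_1$-exit, the same argument applies after exchanging the two variables of $d$, and exchanging exits with entrances. As before, we conclude that $\|\A_1\|\leqslant2\,\|\A_2\|$.

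Finally, the vertex set of any self-avoiding walk has a $0$-high vertex, hence a $T_1$-high $R_1$-exit. Cutting there expresses the walk as the reverse of a walk in $\A_1$, followed by a walk in $\A_1$. Therefore $\|M\|\leqslant\|\A_1\|^2<\infty$, and Theorem~\ref{T:main} is proved. \hfill$\Box$
\bigskip

{\bf Proof of Corollary~\ref{C:main} } \ By Theorem~\ref{T:examples} below, $G$ has a finite index subgroup $H$ satisfying $(*)$. This subgroup is non-amenable, and acts freely on $\Gamma$ with finitely many orbits. So $M$ is bounded. The remaining arguments are standard, and we include them for completeness.

Let $K_n(x,y)$ be the number of self-avoiding walks of length $n$ from $x$ to $y$. We have $K_n\leqslant K_jK_{n-j}$ entrywise for $0\leqslant j\leqslant n$. Summing over $j$ gives $(n+1)\mu^{-n}K_n\leqslant M^2$, so $\mu^{-n}\|K_n\|\to0$. This sequence is submultiplicative, so it decays exponentially. Thus there are $A_1,\varepsilon_1>0$ with
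$$
K_n(x,y)\ \leqslant\ A_1e^{-\varepsilon_1n}\mu^n\ \leqslant\ A_1e^{-\varepsilon_1n}c_n\qquad\text{for all }x,y,n .
$$
If $\varepsilon>0$ is small enough, a ball of radius $\varepsilon n$ has at most $e^{\varepsilon_1n/2}$ vertices. This proves the first assertion.

For the second, put $\chi(z)=\sum c_nz^n$ and $B=\sum_yM(o,y)^2\leqslant\|M\|^2$. We use the bubble inequality of \cite{BFF}; see also \cite{MS}. Given two self-avoiding walks from $o$, cut both at the last vertex $v$ of the first walk which lies on the second. We get two walks from $o$ to $v$, and two walks from $v$ which meet only at $v$. The latter pair forms a single self-avoiding walk with a marked vertex. Counting $H$-orbits shows that, for each $v$, there are $(n+1)c_n$ such pairs of total length $n$. Hence
$$
\chi(z)^2\ \leqslant\ B\,\frac{d}{dz}\big(z\chi(z)\big)\qquad(0<z<1/\mu).
$$
Since $z\leqslant1$, the function $1/(z\chi(z))$ has derivative at most $-1/B$. It is positive, so $z\chi(z)\leqslant B/(\mu^{-1}-z)$.

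We finish as in \cite{HutchcroftSAW}. For $n\geqslant1$ and $z=\frac{n}{(n+1)\mu}$, the Cauchy--Schwarz inequality gives
$$
(n+1)\sqrt{c_nz^n}\ \leqslant\ \sum_{j=0}^n\sqrt{c_jz^j}\,\sqrt{c_{n-j}z^{n-j}}\ \leqslant\ \chi(z)\ \leqslant\ 2B\mu^2(n+1).
$$
Therefore $c_n\leqslant4eB^2\mu^4\cdot\mu^n$. \hfill$\Box$

\begin{remark}
This deduction applies to every graph as in Theorem~\ref{T:main}. Taking $x$ and $y$ adjacent in the bound on $K_n(x,y)$ also shows that self-avoiding polygons have a strictly smaller growth rate than self-avoiding walks. Non-amenability was used only in Lemma~\ref{L:markers}. It cannot be dropped: $\Z^2$ satisfies $(*)$, but its self-avoiding walk is not ballistic \cite{DCH}.
\end{remark}

%==============================================

\section{Condition $(*)$ in hyperbolic and linear groups}\label{S:Examples}

It remains to produce the semigroups. The three constructions below are versions of known arguments. The first is suggested by Bestvina's remark in \cite{CW}. The second is a ping-pong argument, related to the extension lemma of \cite{Yang}. The third follows Abels, Margulis and Soifer \cite{AMS}.

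We shall use the following fact, which is established in the proof of the Tits alternative \cite{Tits}. Suppose that a finitely generated linear group is not virtually solvable. Then some finite index subgroup has an irreducible representation into $SL(V)$, where $V$ has finite dimension at least two over a local field, with two properties. The Zariski closure of the image is connected, and some element of the image has a unique eigenvalue of maximal absolute value, which is simple.

\begin{theorem}\label{T:examples}
A finitely generated group satisfying (a), (b) or (c) of Corollary~\ref{C:main} has a finite index subgroup $H$ satisfying Condition~$(*)$.
\end{theorem}

\begin{proof}
\emph{Case (a).} Let $H$ be the whole group, and let $\phi\colon H\to\R$ be unbounded, with $|\phi(gh)-\phi(g)-\phi(h)|\leqslant\Delta$ for all $g,h$. Since $\phi(g)+\phi(g^{-1})$ is bounded, $\phi$ is unbounded above. We take $\ell=\phi+\Delta$, $\Sigma=H$, $F=\{1\}$ and $C=2\Delta$.

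\smallskip
\emph{Case (b).} Again let $H$ be the whole group. Fix a base point in the space, and let $\ell(g)$ be the distance by which $g$ moves it. We identify elements of $H$ with the corresponding orbit points, and write $(\cdot|\cdot)$ for the Gromov product at the base point. Choose $\delta>0$ such that $(x|z)\geqslant\min\{(x|y),(y|z)\}-\delta$ for all points of the space and of its boundary. We shall use the identities
$$
\ell(gh)=\ell(g)+\ell(h)-2(g^{-1}|h),\qquad(gh|g)=\ell(g)-(g^{-1}|h).
$$
Let $a$ and $s$ be the two loxodromic elements. Denote their attracting and repelling points by $\xi_\pm$ and $\eta_\pm$, respectively. Put $K=(\xi_-|\xi_+)+2\delta$. Then
\begin{equation}\label{E:pingpong}
(g^{-1}|\xi_-)>K\ \text{ and }\ (h|\xi_+)>K\quad\Longrightarrow\quad(g^{-1}|h)\leqslant K .
\end{equation}
Let $\Sigma$ be the semigroup generated by
$$
\Sigma_0=\{\,g\ \mid\ (g|\xi_+)>K+\delta,\ \ (g^{-1}|\xi_-)>K+\delta,\ \ \ell(g)>2K+\delta\,\}.
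$$
Every element $h$ of $\Sigma$ satisfies $(h|\xi_+)>K$. Indeed, if this holds for $h$, and $g\in\Sigma_0$, then $(gh|g)>K+\delta$ by \eqref{E:pingpong}, and hence $(gh|\xi_+)>K$. Symmetrically, $(h^{-1}|\xi_-)>K$ for all $h\in\Sigma$. So \eqref{E:pingpong} gives the second part of $(*)$, with $C=2K$.

Fix $m$ so large that $(a^{\pm m}\eta_\pm|\xi_\pm)>K+5\delta$, and put $f_1=a^n$ and $f_2=a^ms^na^m$. As $n\to\infty$, the points $f_1^{\pm1}$ and $f_2^{\pm1}$ converge to the distinct boundary points $\xi_\pm$ and $a^{\pm m}\eta_\pm$. So there is $K'$ such that, for all large $n$,
$$
(f_i^{\pm1}|\xi_\pm)>K+3\delta\qquad\text{and}\qquad(f_1^{\pm1}|f_2^{\pm1})\leqslant K'-\delta ,
$$
while $\Lambda=\min_i\ell(f_i)$ tends to infinity. Fix such an $n$ with $\Lambda>2K'+2K+3\delta$, and put $F=\{f_1,f_2\}\subset\Sigma_0$.

Given $g\in H$, at least one $f\in F$ satisfies $(f^{-1}|g)\leqslant K'$. Likewise, at least one $f'\in F$ satisfies $((fg)^{-1}|f')\leqslant K'$. For $h=fgf'$ we get
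$$
(fg|f)\geqslant\Lambda-K',\qquad(h|fg)\geqslant\Lambda-2K',\qquad\ell(h)\geqslant(h^{-1}|f'^{-1})\geqslant\Lambda-K' .
$$
It follows that $h\in\Sigma_0$.

\smallskip
\emph{Case (c).} If the image is virtually solvable, then it has a finite index subgroup which maps onto $\Z$, because it is infinite and finitely generated. Case (a) then applies. Otherwise, let the finite index subgroup $H$ act on $V$ as in the fact recalled above. Let $a\in H$ have a simple dominant eigenvalue $\lambda$; note that $|\lambda|>1$. Then $\lambda^{-n}a^n$ converges to a projection $P\colon x\mapsto\xi(x)v$, where $\xi$ is a linear form and $\xi(v)=1$.

Complete $v$ to a basis using vectors in $\ker\xi$, and give $V$ the maximum norm in this basis. Put $\ell(g)=\log\|g\|$, which is subadditive and unbounded above. Writing vectors as $tv+y$ with $y\in\ker\xi$, define
$$
Q=\{tv+y\ \mid\ t\neq0,\ \|y\|\leqslant|t|\},\qquad Q'=\{tv+y\ \mid\ \|y\|<|t|/2\}.
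$$
Let $\Omega$ be the set of endomorphisms of $V$ which map $Q$ into $Q'$. It is an open semigroup, is invariant under multiplication by non-zero scalars, and contains $P$. Let $\Sigma$ be the set of elements of $H$ whose action on $V$ belongs to $\Omega$.

If $g\in\Sigma$, the form $\xi\circ g$ does not vanish on $Q$. Hence $|\xi(gy)|\leqslant\|y\|\,|\xi(gv)|$ for $y\in\ker\xi$. Since $\|x\|=|\xi(x)|$ on $Q$, we deduce that
$$
\|gx\|\leqslant2\,\|gv\|\,\|x\|\quad(x\in Q),\qquad\|gx\|\geqslant\tfrac12\,\|gv\|\,\|x\|\quad(x\in Q').
$$
Writing a vector $tv+y$ of norm at most $1$ as $(t-1)v+(v+y)$, we get $\|g\|\leqslant4\|gv\|$. So for $g,h\in\Sigma$,
$$
\|gh\|\ \geqslant\ \|ghv\|\ \geqslant\ \tfrac12\,\|gv\|\,\|hv\|\ \geqslant\ \tfrac1{32}\,\|g\|\,\|h\| .
$$
This is the second part of $(*)$.

Next, let $O=\{s\in H\mid\xi(sv)\neq0\}$. For $s\in O$ and all large $n$, both $a^n$ and $a^nsa^n$ belong to $\Sigma$. So the group generated by $\Sigma$ contains $O$. As $O$ is non-empty and Zariski open, connectedness gives $O\cdot O=H$. Thus $\Sigma$ generates $H$, and consequently $\Sigma x$ spans $V$ for every $x\neq0$.

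Let $Y$ be a non-zero endomorphism of $V$. By what we have just shown, there are $s,s'\in\Sigma$ with $\xi(sYs'v)\neq0$. Then $\lambda^{-2n}a^nsYs'a^n$ converges to a non-zero multiple of $P$. For large $n$, the elements $f=a^ns$ and $f'=s'a^n$ of $\Sigma$ therefore satisfy $fYf'\in\Omega$. The same pair works on a neighbourhood of $Y$ in the projective space of $\operatorname{End}(V)$. This space is compact, so finitely many pairs suffice, and their members form the set $F$.
\end{proof}

\begin{remark}\label{R:limits}
Condition $(*)$ forces $H$ to contain an element of infinite order, namely the element $a$ of Section~\ref{S:Proofs}. Our method therefore says nothing about non-amenable torsion groups, for example. We do not know whether self-avoiding walk is ballistic on their Cayley graphs.
\end{remark}

%==============================================

\end{document}
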